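# An Eyring–Kramers Law for Irreversible Waves, Patterns and Oscillations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the sharp small-noise asymptotics of the lifetime of a stable pattern in a semilinear parabolic system with additive noise. We assume no gradient structure, no reversibility, no knowledge of the invariant measure and no smoothness of the quasipotential. The noise may be space-time white, coloured or degenerate. The main hypothesis is that the cheapest escape routes end at saddles with one unstable direction. If these routes are nondegenerate, the lifetime is asymptotically exponential with rate $c\,e^{-S/\epsilon^2}$, where $c$ is given by a Fredholm determinant. For analytic nonlinearities no nondegeneracy is needed, and the rate is $c\,\epsilon^{-\nu}|\log\epsilon|^m e^{-S/\epsilon^2}$ with $\nu$ rational. The same law holds for traveling waves and oscillations with a continuous symmetry. In finite dimensions we obtain, for additive noise, a proof of the formula predicted by Bouchet and Reygner.

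## 1 Introduction

A pattern that is stable in a deterministic medium has a finite lifetime in a noisy one. A pulse fails to propagate, a bump of activity collapses, or an oscillation dies out. Consider

$$du_t=[Au_t+F(u_t)]\,dt+\epsilon B\,dW_t, \tag{1.1}$$

started at a stable pattern or wave $\varphi$, and let $\tau$ be the time at which the pattern is lost.

MacLaurin [22] proved, in a general framework with continuous symmetries, that $\tau$ exceeds $\exp(C\epsilon^{-2})$ with high probability, for a constant $C$ that is not optimal. Later work has extended bounds of this type [8] and has described the wandering of the phase on shorter timescales [14]. The aim of this paper is to determine $\mathbb E[\tau]$ up to a factor $1+o(1)$.

The most likely escape is produced by an *instanton*: a forcing $h$ of least energy $S=\frac12\|h\|^2_{L^2}$ that destroys the pattern. When the instantons are nondegenerate, we prove that

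$$\frac1{\mathbb E[\tau]}\sim\sum_h\frac1{2\pi}\,\frac{\|\dot h\|}{\|h\|}\,\frac{e^{-S/\epsilon^2}}{\sqrt{\det{}'(1-Q_h)}}. \tag{1.2}$$

The sum is over instantons modulo time shifts, and $Q_h$ is an explicit trace-class operator. The results are as follows.

- Theorem 5.1 proves (1.2), together with an exponential limit law for $\tau$.
- The same theorem gives the form of the rate for analytic $F$, however degenerate the instantons are. In that class, the prefactor is independent of $\epsilon$ exactly when all instantons are nondegenerate.
- Theorem 6.1 treats waves and oscillations. The stable wave and the saddle may travel at different speeds.
- Theorem 7.1 evaluates the determinant in finite dimensions when the quasipotential is smooth. The result is the Bouchet–Reygner formula.

The exponent $S$ belongs to Freidlin–Wentzell theory [15, 26], and the exponential law in finite dimensions goes back to Day [12]. The prefactor is known for gradient diffusions [10] and gradient SPDEs [3, 5]. It is also known for irreversible diffusions whose invariant measure is an explicit Gibbs measure [18, 19, 20]. For non-Gibbsian diffusions with a smooth potential, sharp results are available for exit through a non-characteristic boundary [21], which excludes passage over a saddle.

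Most models of biological waves and patterns have none of this structure. Even a gradient equation generally becomes irreversible when its noise is spatially correlated. For such systems the prefactor has been computed formally [9, 16, 23]. Maier and Stein [23] also found that the quasipotential is typically not twice differentiable at the saddle, which obstructs the usual local analysis there. We know of no earlier proof of an Eyring–Kramers law for general irreversible drifts, in finite or infinite dimensions.

We avoid both the invariant measure and the quasipotential by working with noise paths on the whole time axis. Near an instanton, the paths that destroy the pattern lie on one side of a smooth hypersurface. Its defining function depends exponentially weakly on the distant past and future. This permits Laplace's method on time windows of diverging length. The instanton can occur at any time, and this freedom produces the factor $\|\dot h\|/(2\pi\|h\|)$, as in Rice's formula for level crossings.

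Several tools are classical. Laplace's method for Gaussian measures, including the reduction of degenerate minima to finite dimensions, is developed in [2, 4, 13]. Curvature determinants for rare events on a fixed time interval appear in [11, 27]. The linear theory in Section 4 follows Palmer [25]. The moving frame in Section 6 comes from the freezing method [6] and the phase adaptation of Krüger and Stannat [17].

Our setting is narrower than that of [22] in three respects. The noise is additive, the semigroup is compact, and for waves the law of the noise must respect the symmetry.

Section 2 states the assumptions and Section 3 gives examples. Section 4 constructs the hypersurface, and Section 5 proves the main theorem. Sections 6 and 7 treat waves and finite-dimensional diffusions.

*Notation.* $\mathcal X_0$ is the space of bounded continuous paths $\mathbb R\to X$, where $X$ is the state space. Put $\|v\|_\kappa=\sup_te^{-\kappa|t|}\|v(t)\|$. For $\kappa>0$, $\mathcal X_\kappa$ is the completion of $\mathcal X_0$ in this norm. We write $\|v\|_J$ for the supremum over an interval $J$, and $\theta_sv=v(s+\cdot)$. The noise space is $H$, and $\mathcal H=L^2(\mathbb R;H)$. Elements of $\mathcal H$ are called controls. For a control $g$, put $I(g)=\frac12\|g\|^2$ and $W(g)=\int\langle g,dW\rangle$.

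## 2 Problem Setup

### 2.1 General Assumptions

Let $X\subset Y$ be separable Banach spaces with continuous inclusion. Let $W$ be a two-sided cylindrical Wiener process on a separable Hilbert space $H$.

**Assumption 1.** $A$ generates a $C_0$-semigroup $P_t$ on $Y$ that restricts to a $C_0$-semigroup on $X$. For $t>0$ the operator $P_t$ is compact on $X$, and for some $\mathfrak a<1$,
$$\|P_t\|_{X\to X}\le Ce^{-t},\qquad\|P_t\|_{Y\to X}\le Ct^{-\mathfrak a}e^{-t}.$$

**Assumption 2.** $B:H\to Y$ is bounded and injective, and $\int_0^1\|P_tB\|^2_{H\to X}\,dt<\infty$. The stationary process $Z(t)=\int_{-\infty}^tP_{t-s}B\,dW_s$ has continuous paths in $X$.

**Assumption 3.** $F:X\to Y$ is bounded and Lipschitz, and is $C^\infty$ on a bounded open set $D$. The point $\varphi\in D$ is an equilibrium, and the semigroup of $A+DF(\varphi)$ decays exponentially.

We study $\tau=\inf\{t\ge0:u_t\notin D\}$. The decay of $P_t$ can be arranged by moving a multiple of the identity from $A$ to $F$. Injectivity of $B$ can be arranged by shrinking $H$. Since $\tau$ does not depend on $F$ outside $D$, polynomial nonlinearities are covered after a cutoff.

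Define
$$\mathcal Pv(t)=\int_{-\infty}^tP_{t-s}v(s)\,ds,\qquad\mathcal Cg=\mathcal P(Bg).$$
The map $\mathcal C:\mathcal H\to\mathcal X_0$ is bounded and injective, and $\mathcal Cg(t)\to0$ as $|t|\to\infty$.

We say that $u$ is a *solution with forcing $z$* on an interval if, for $s<t$ in that interval,
$$u(t)-z(t)=P_{t-s}\big(u(s)-z(s)\big)+\int_s^tP_{t-r}F(u(r))\,dr. \tag{2.1}$$
For bounded paths on $\mathbb R$ this reads $u=\mathcal PF(u)+z$. The mild solution of (1.1) has forcing $\epsilon Z$, and the controlled equation $\dot u=Au+F(u)+Bg$ has forcing $\mathcal Cg$.

Let $\mathcal B$ be the basin of attraction of $\varphi$. By linear stability there are $\rho,c>0$ such that, if $\|u(s)-\varphi\|\le\rho$ and $\|z\|_{[s,t]}\le\rho$, then
$$\|u(t)-\varphi\|\le Ce^{-c(t-s)}\|u(s)-\varphi\|+C\|z\|_{[s,t]}. \tag{2.2}$$
We take $\rho$ so small that these solutions stay in a closed ball contained in $D\cap\mathcal B$.

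For each control $g$ there is a unique solution $u^g$ with forcing $\mathcal Cg$ and $u^g(-\infty)=\varphi$. Call $g$ *returning* if $u^g(+\infty)=\varphi$. Define the barrier and the well by
$$S=\inf\{I(g):g\text{ is not returning}\},\qquad\mathcal W=\overline{\{u^g(t):I(g)\le S,\ t\in\mathbb R\}}.$$
By (2.2), $S>0$. An *instanton* is a non-returning control $h$ with $I(h)=S$. The set of instantons is denoted by $\mathcal I$.

A *saddle* is a hyperbolic equilibrium whose unstable spectrum is one simple eigenvalue $\lambda>0$, with a left eigenvector $\psi$ satisfying $B^*\psi\ne0$. Its unstable manifold has two branches.

**Assumption 4.** $S<\infty$ and $\mathcal W\subset D$. For every instanton $h$, the path $u^h(t)$ converges to a saddle as $t\to\infty$. One branch of the unstable manifold of this saddle lies in $\mathcal B$, and the other leaves $\overline D$.

The last assumption excludes deeper traps inside $D$. It is used only for convergence of moments.

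**Assumption 5.** From every point of $\overline D$, some control with $I(g)<S$ steers the solution into $\mathcal B$ or out of $\overline D$.

We use the following standard facts on Gaussian measures [7]. For each $\kappa>0$, $Z$ is a Gaussian element of $\mathcal X_\kappa$ with Cameron–Martin space $\mathcal C\mathcal H$. Consequently:

- $\mathcal C:\mathcal H\to\mathcal X_\kappa$ is compact.
- $\mathbb E\exp(c\|Z\|_\kappa^2)<\infty$ for some $c>0$ (Fernique).
- $Z=\sum_iW(e_i)\mathcal Ce_i$, almost surely and in $L^2$, for every orthonormal basis $(e_i)$ of $\mathcal H$.
- If $E$ is closed and $\mathbb P(Z\in E)\ge\frac12$, then $\mathbb P\big(Z\notin E+\{\mathcal Cg:I(g)\le r\}\big)\le e^{-r}$ (Borell).

### 2.2 Compactness of the Instantons

We first explain how to restart a solution. Let $u$ have forcing $\mathcal Cg+r$ on $[t_0,\infty)$. Then $u(t\vee t_0)$ is a solution on $\mathbb R$ with forcing $\mathcal C(g1_{[t_0,\infty)})+\tilde r$, where
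$$\tilde r(t)=O(\|u(t_0)-\varphi\|)\ \ (t\le t_0),\qquad\tilde r(t)=r(t)+P_{t-t_0}\big(\tilde r(t_0)-r(t_0)\big)\ \ (t\ge t_0). \tag{2.3}$$

**Lemma 2.1.** Let $u_n=\mathcal PF(u_n)+\mathcal Cg_n+r_n$, where
$$\|r_n\|_0\to0,\qquad\limsup_nI(g_n)\le S,\qquad\lim_n\limsup_{t\to-\infty}\|u_n(t)-\varphi\|=0.$$
Then, along a subsequence, one of the following holds.

(a) The paths $u_n$ stay within distance $o(1)$ of a compact subset of $\mathcal B\cap\mathcal W$.

(b) Suitable time shifts of $g_n$ converge in $\mathcal H$ to an instanton.

*Proof.* The values of $u_n-r_n$ lie in a fixed compact set. For any times $s_n$, along a subsequence, $\theta_{s_n}g_n\to g$ weakly and $\theta_{s_n}u_n\to u$ locally uniformly, where $u=\mathcal PF(u)+\mathcal Cg$. If $u((-\infty,0])$ lies in a compact subset of $\mathcal B$, then $u=u^g$. Indeed, the unforced flow takes that set to $\varphi$ uniformly, and $\mathcal Cg(-\infty)=0$.

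Call the sequence *confined* if the compact set of all limit points of sequences $u_n(s_n)$ lies in $\mathcal B$. Each such point is then of the form $u^g(0)\in\mathcal W$, so (a) holds.

Say that the sequence has level $a$ if $\limsup I(g_n)\le a$. By (2.2), sequences of small level are confined. Suppose that $a\le S$ and that every sequence of level $a/2$ has a confined subsequence. Take a sequence of level $a$, and shift time so that half of $I(g_n)$ is spent before time $0$. Switching the control off at time $0$ gives a sequence of level $a/2$. Hence the limit $(u,g)$ satisfies $u=u^g$.

If $g$ is not returning, then $I(g)\ge S\ge\limsup I(g_n)$. Thus $a=S$, the convergence is strong, and (b) holds.

If $g$ is returning, then $u^g(t)\in\mathcal B$ for all $t$. Otherwise $g1_{(-\infty,t]}$ would be non-returning, would have action at least $S$, and so would equal $g$. Choose $t_n\to\infty$ so slowly that $\|u_n-u^g\|_{[0,t_n]}\to0$. Restarting at $t_n$ by (2.3) gives another sequence of level $a/2$. Therefore a subsequence of $u_n$ is confined.

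Starting from $a=2^{-j}S$ with $j$ large and doubling $j$ times proves the lemma. ∎

Apply the lemma with $r_n=0$ to non-returning controls with $I(g_n)\to S$. Alternative (a) would make $g_n$ returning for large $n$. Hence **$\mathcal I$ is nonempty, and compact modulo time shifts.**

## 3 Examples

### 3.1 Diffusions and Reaction-Diffusion Systems

Finite-dimensional diffusions with additive noise are obtained by taking $X=Y=\mathbb R^N$ and $A=-1$.

For a reaction-diffusion-advection system on a circle, take $X=C(\mathbb S^1;\mathbb R^N)$, $Y=X+\partial_xX$ and $A=\mathsf D\partial_x^2-2$, with $\mathsf D$ positive and diagonal. Then $\|P_t\|_{Y\to X}\le Ct^{-1/2}e^{-t}$ and $\|P_t\|_{L^2\to X}\le Ct^{-1/4}e^{-t}$. Assumptions 1 and 2 hold for every bounded injective $B$ with values in $L^2$, which includes space-time white noise. Nonlinearities $f(u)+\partial_xg(u)$ with polynomial $f$ and $g$ are analytic from $X$ to $Y$.

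### 3.2 Bistable Systems

Suppose that the only bounded entire solutions of the unforced equation are two linearly stable equilibria $\varphi,\varphi_+$, a saddle, and two orbits joining the saddle to $\varphi$ and to $\varphi_+$. Suppose also that $S<\infty$. Let $D$ be a ball containing $\mathcal W$, with a small closed ball about $\varphi_+$ removed.

Then Assumptions 4 and 5 hold. The limit set of $u^g$ is connected and chain recurrent [24], so it is a single equilibrium. The controls leading to $\varphi_+$ form an open set, which cannot contain a minimizer. Every instanton therefore leads to the saddle. Since $B^*\psi\ne0$, an arbitrarily small control moves a solution off the stable manifold of the saddle.

One instance is $\partial_tu=\partial_x^2u+u-u^3+\epsilon B\dot W$ on a circle of length less than $2\pi$, where the range of $B$ contains the constants. The Poincaré inequality shows that bounded entire solutions are constant in space. The maximum principle, applied to $u-\mathcal Cg$, bounds $\mathcal W$ independently of the cutoff. For general $B$ this process is irreversible.

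### 3.3 Spatially Distributed Oscillations

Consider the quintic complex Ginzburg–Landau equation on a circle,
$$\partial_tu=\mathsf d\,\partial_x^2u+\Omega(|u|^2)u+\epsilon B\dot W.$$
Here $\Omega$ is a complex quadratic polynomial with $\operatorname{Re}\Omega(r)=-(r-r_1)(r-r_2)$ and $0<r_1<r_2$. The operator $B$ is complex linear, and its range contains the constants. The equation is symmetric under $u\mapsto e^{i\alpha}u$. For large $\mathsf d$ it has a stable oscillation with $|u|^2=r_2$ and an unstable one with $|u|^2=r_1$, in general of different frequencies.

Bounded entire solutions are then constant in space, so the argument of Section 3.2 applies modulo rotation. Moreover, elements of $\mathcal W$ are nearly constant and avoid the ball $\|u\|^2<r_1$, which is attracted to $0$. Thus $\Theta(u)=\int u\,dx$ does not vanish on $\mathcal W$, and Theorem 6.1 gives the lifetime of the oscillation.

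## 4 Definition of the Threshold Functional

Throughout this section we fix an instanton $h$. Write $\bar u=u^h$, $\bar z=\mathcal Ch$ and $\varphi_*=\bar u(+\infty)$. We construct a functional $\Gamma$ whose sign decides whether a forcing close to $\bar z$ destroys the pattern.

### 4.1 Linearization about an Instanton

Let $M$ be the time-one map of the linearization at $\varphi_*$, and let $x^s$ denote the stable component of $x$. Choose an equivalent norm $|x|=\max(|\psi(x)|,|x^s|)$ in which $M$ is a strict contraction on $\ker\psi$. Consider
$$x_{n+1}=(M+E_n)x_n+b_n. \tag{4.1}$$
If $|E_n|$ and $|b_n|$ are uniformly small, the sets
$$\mathcal K^\pm=\{x:\pm\psi(x)>\max(1,|x^s|)\}$$
are forward invariant. Inside them, $|\psi(x_n)|$ grows by a factor of at least $e^{\lambda/2}$ per step. A sequence that never enters them is bounded.

Define $\mathcal Lv=v-\mathcal P(DF(\bar u)v)$.

**Lemma 4.1.** There are $\kappa_0\in(0,1)$ and a linear functional $\ell$ on $\mathcal X_0$ such that $\mathcal L:\mathcal X_0\to\ker\ell$ is a bijection. Both $\ell$ and $\mathcal L^{-1}$ are bounded for the norms $\|\cdot\|_\kappa$ with $0\le\kappa\le\kappa_0$. Moreover
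$$\ell(\mathcal Cg)=\langle h,g\rangle\qquad\text{for all }g\in\mathcal H. \tag{4.2}$$

*Proof.* Take $n_0$ large and $\kappa_0$ small. On $(-\infty,-n_0]$ the equation $\mathcal Lv=\zeta$ is, in each norm, a small perturbation of the stable equation at $\varphi$. It has a unique bounded solution there, and this continues uniquely to $\mathbb R$. We call it the *causal* solution.

For $n\ge n_0$ the values $v(n)$ satisfy (4.1), with $E_n$ small and $|b_n|\le C\|\zeta\|_{[n,n+1]}$. The bounded solutions of (4.1) are characterized by
$$x_n^s=M^{n-n_0}x^s_{n_0}+\sum_{j=n_0}^{n-1}M^{n-1-j}(E_jx_j+b_j)^s,\qquad\psi(x_n)=-\sum_{j\ge n}e^{-\lambda(j+1-n)}\psi(E_jx_j+b_j).$$
For given $x^s_{n_0}$ this is a contraction in each weighted norm. Solve it with $x^s_{n_0}=v(n_0)^s$, and put $\ell(\zeta)=\psi(v(n_0)-x_{n_0})$. The causal solution is bounded exactly when $\ell(\zeta)=0$, and the stated bounds follow.

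Next we show that $\ell\circ\mathcal C\ne0$. Since $B^*\psi\neq0$, some compactly supported control drives the linearization at $\varphi_*$ from $0$ into $\mathcal K^+$. A late shift $g_1$ of that control does the same for $\mathcal L$. Its causal solution is unbounded, so $\ell(\mathcal Cg_1)\ne0$.

For small $g$, the implicit function theorem now solves
$$u-\mathcal PF(u)=\mathcal C(h+g-cg_1)$$
with $u$ uniformly close to $\bar u$ and $c=\ell(\mathcal Cg)/\ell(\mathcal Cg_1)+O(\|g\|^2)$. The control $h+g-cg_1$ is not returning, so its action is at least $S$. Differentiating at $g=0$ gives
$$\langle h,g\rangle=\langle h,g_1\rangle\,\ell(\mathcal Cg)/\ell(\mathcal Cg_1).$$
Since $h\ne0$, we may rescale $\ell$ so that (4.2) holds. ∎

### 4.2 The Threshold

By (4.2), $\ell(\bar z)=2S\neq0$. Hence $(v,c)\mapsto\mathcal Lv+c\bar z$ is an isomorphism from $\mathcal X_0\times\mathbb R$ to $\mathcal X_0$. For $z$ in a small ball of $\mathcal X_0$ about $\bar z$, the implicit function theorem gives a unique pair $(u_*(z),\Gamma(z))$ near $(\bar u,0)$ such that
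$$u_*-\mathcal PF(u_*)=z-\Gamma(z)\bar z. \tag{4.3}$$
The closure of $\bar u(\mathbb R)$ is a compact subset of $D$. Therefore $\Gamma$ is $C^4$, and it is analytic if $F$ is analytic on $D$. By uniqueness and by differentiation,
$$\Gamma(z+c\bar z)=\Gamma(z)+c,\qquad D\Gamma(\bar z)=\ell/(2S). \tag{4.4}$$

From now on put $\kappa=\kappa_0/6$. After shrinking the ball,
$$|D^j\Gamma(z)[\zeta_1,\dots,\zeta_j]|\le C\prod_i\|\zeta_i\|_{2\kappa},\qquad j=1,2,3. \tag{4.5}$$
To see this, differentiate (4.3) $j$ times. The operator acting on $(D^ju_*,D^j\Gamma)$ is a small perturbation of the above isomorphism in every weighted norm. The remaining terms are multilinear in lower derivatives, and are estimated in $\|\cdot\|_{2j\kappa}$. In particular, these derivatives of $\Gamma$ extend continuously to $\mathcal X_{2\kappa}$.

**Lemma 4.2.** There is $\delta>0$ with the following property. Suppose that $u=\mathcal PF(u)+z$, that $\|z-\bar z\|_0\le\delta$, and that $\limsup_{t\to-\infty}\|u(t)-\varphi\|\le\delta$. Put $\gamma=\Gamma(z)$ and $t_\gamma=\delta^{-1}(1+|\log|\gamma||)$.

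(i) If $\gamma>0$, then $u$ leaves $\overline D$ during $[0,t_\gamma]$.

(ii) If $\gamma<0$, then $u$ never leaves $D$, and $\|u(t)-\varphi\|\le\rho$ for $t\ge t_\gamma$.

*Proof.* It suffices to prove the conclusion along a subsequence of any sequence of data with $\delta\to0$ and $\gamma$ of fixed sign. Along such a sequence, $u_*=u_*(z)\to\bar u$ uniformly on $\mathbb R$, and $u\to\bar u$ uniformly on each half-line $(-\infty,t]$.

The quotient $v=(u-u_*)/\gamma$ satisfies
$$v-\mathcal P(Gv)=\bar z,\qquad G=\int_0^1DF\big(u_*+s(u-u_*)\big)\,ds,$$
for as long as $u$ remains near $u_*$. Thus $v$ converges on half-lines to the causal solution of $\mathcal Lv=\bar z$. That solution is unbounded because $\ell(\bar z)\ne0$. After fixing the sign of $\psi$, we conclude that $v(n_1)\in\mathcal K^+$ at some large fixed integer $n_1$.

Fix a small $\rho_1>0$. While $|u(n)-u_*(n)|\le\rho_1$, the values $v(n)$ obey (4.1) with small $E_n$ and $b_n$. They therefore remain in $\mathcal K^+$ and grow geometrically. The first integer $n_2\ge n_1$ with $|u(n_2)-u_*(n_2)|>\rho_1$ satisfies
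$$n_2\le n_1+C|\log|\gamma||,\qquad n_2\to\infty.$$

A subsequence of $\theta_{n_2}u$ converges locally uniformly to an unforced entire solution $w$. It stays within $O(\rho_1)$ of $\varphi_*$ for $t\le0$, and $\operatorname{sgn}(\gamma)\psi(w(0)-\varphi_*)\ge\rho_1$. Hence $w$ is the branch of the unstable manifold selected by the sign of $\gamma$.

Apply this to $u=u^{(1+\gamma)h}$ with $\gamma\uparrow0$. These paths lie in $\mathcal W$, so the negative branch lies in $\mathcal W\subset D$. By Assumption 4, the positive branch leaves $\overline D$ and the negative branch tends to $\varphi$. This proves (i).

In case (ii), $u$ is close to $\bar u$ until $n_1$ and close to $\varphi_*$ until $n_2$. It then follows the negative branch into a small neighborhood of $\varphi$, where (2.2) applies. ∎

Put $T=\lfloor1/\epsilon\rfloor$. For a path $\zeta$, let $\zeta^T(t)=\zeta\big((-T)\vee(t\wedge T)\big)$, and define
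$$\Gamma^T(z)=\Gamma\big(\bar z+(z-\bar z)^T\big).$$

**Corollary 4.3.** The following holds if $\delta$, and then $\epsilon$, is small enough. Let $u$ have forcing $z$ on $[-T,T]$, with $\|z-\bar z\|_{[-T,T]}<\delta$ and $\|u(-T)-\varphi\|\le\delta$.

(i) If $\Gamma^T(z)>\epsilon^3$, then $u$ leaves $\overline D$ during $[0,T]$.

(ii) If $\Gamma^T(z)\le-\epsilon^3$, then $u$ stays in $D$ on $[-T,T]$, and $\|u(\sqrt T)-\varphi\|\le\rho$.

*Proof.* Continue $u$ forward with forcing $z_1=\bar z+(z-\bar z)^T$. Restart it at $-T$ using (2.3) with $g=0$. The new forcing differs from $z_1$ by $O(\delta)$ in $\|\cdot\|_0$, and by $O(e^{-\kappa T})$ in $\|\cdot\|_{2\kappa}$. By (4.5), its threshold is $\Gamma^T(z)+O(e^{-\kappa T})$. Now apply Lemma 4.2. ∎

### 4.3 The Second Variation

Put $\Psi(\zeta)=S(1-\Gamma(\bar z+\zeta))^2$. For small $g\perp h$, equation (4.3) shows that the control $(1-\Gamma(\bar z+\mathcal Cg))h+g$ is not returning. Its action is therefore
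$$\mathcal A(g)=\Psi(\mathcal Cg)+\tfrac12\|g\|^2\ge S=\mathcal A(0).$$

Let $q=2S\,D^2\Gamma(\bar z)$. Define the compact symmetric operator $Q_h$ on $h^\perp$ by $\langle Q_hg,g'\rangle=q[\mathcal Cg,\mathcal Cg']$. Then $D^2\mathcal A(0)=1-Q_h\ge0$. Differentiating (4.3) twice gives
$$q[\zeta,\zeta]=\ell\big(\mathcal P\,D^2F(\bar u)[v,v]\big),\qquad v=\mathcal L^{-1}\zeta,\quad\zeta\in\ker\ell. \tag{4.6}$$
In Hamiltonian notation, the right side is $\int\langle p,D^2F(\bar u)[v,v]\rangle\,dt$, where $p$ is the momentum along the instanton and $h=B^*p$.

Let $K=\ker(1-Q_h)$ and $d=\dim K$. Let $\mathcal H'$ be the orthogonal complement of $\mathbb Rh\oplus K$. Take an eigenbasis $(e_i)$ of $Q_h$ in $\mathcal H'$, with eigenvalues $\mu_i$, so that $\sup_i\mu_i<1$. Put $Z'=\sum_iW(e_i)\mathcal Ce_i$.

This series converges in $L^2$ in any order, so $\sum_i\mu_i=\mathbb E\,q[Z',Z']$ converges in any order. Thus $Q_h$ is trace class, $q[Z',Z']=\sum_i\mu_iW(e_i)^2$, and
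$$\mathbb E\,e^{q[Z',Z']/2}=\prod_i(1-\mu_i)^{-1/2}=:\det{}'(1-Q_h)^{-1/2}. \tag{4.7}$$
The variable $e^{q[Z',Z']/2}$ also has a finite moment of some order greater than one.

For small $y\in K$, the implicit function theorem gives a unique small critical point $g_y\in\mathcal H'$ of $g\mapsto\mathcal A(y+g)$. Define
$$\mathcal S(y)=\mathcal A(y+g_y),\qquad\zeta_y=\mathcal C(y+g_y),\qquad h_y=(1-\Gamma(\bar z+\zeta_y))h+y+g_y.$$
The function $\mathcal S$ is analytic if $F$ is.

**Lemma 4.4.** The instantons near $h$ are exactly the $h_y$ with $\mathcal S(y)=S$. The time derivative $\dot h$ exists in $\mathcal H$ and belongs to $K\setminus\{0\}$. If $d=1$, then $\mathcal S\equiv S$ near $0$, and the $h_y$ are shifts of $h$.

*Proof.* The path of an instanton neither returns nor leaves $D$. By Lemma 4.2, an instanton near $h$ therefore has $\Gamma=0$, and it corresponds to a minimum of $\mathcal A$. This proves the first claim.

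The map $y\mapsto h_y$ is an embedding with tangent space $K$ at $h$. Choose $\phi_1,\dots,\phi_d\in C_c^\infty(\mathbb R;H)$ such that the pairings $\langle\phi_i,\cdot\rangle$ are coordinates on its image. The shifts $\theta_sh$ lie in that image for small $s$, and their coordinates are smooth in $s$. Hence $\theta_sh=h_{y(s)}$ for a $C^1$ curve $y(s)$, and $\dot h=y'(0)\in K$. This vector is nonzero because $h$ is not constant. The last claim follows. ∎

We call $h$ **nondegenerate** if $d=1$. In that case we put
$$c(h)=\frac1{2\pi}\,\frac{\|\dot h\|}{\|h\|}\,\det{}'(1-Q_h)^{-1/2}. \tag{4.8}$$

## 5 Sharp Asymptotics of the Lifetime

We can now state the main theorem.

**Theorem 5.1.** Suppose that Assumptions 1–4 hold, and that either every instanton is nondegenerate or $F$ is real analytic on $D$. There are $c>0$, a rational $\nu\ge0$ and an integer $m\ge0$ such that, with
$$k_\epsilon=c\,\epsilon^{-\nu}|\log\epsilon|^m\,e^{-S/\epsilon^2},$$
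we have
$$\lim_{\epsilon\to0}\mathbb P(k_\epsilon\tau>t)=e^{-t}\qquad\text{for all }t>0,$$
uniformly over initial conditions with $\|u_0-\varphi\|\le\rho$. Furthermore:

(i) If every instanton is nondegenerate, there are finitely many modulo time shifts. In this case $\nu=m=0$, and $c$ is the sum of their constants $c(h)$.

(ii) If some instanton is degenerate, then $\nu>0$.

(iii) Under Assumption 5, all moments of $k_\epsilon\tau$ converge. In particular, $\mathbb E[\tau]\sim1/k_\epsilon$.

For analytic $F$ we use the following consequence of resolution of singularities ([1, Section 7]; see also [28]).

> **(L)** Let $\phi\ge0$ be real analytic near $0\in\mathbb R^d$, with $\phi(0)=0$. There are a neighborhood $O$ of $0$, a rational $\mu\ge0$ and an integer $m\ge0$ such that $N^\mu(\log N)^{-m}\int ae^{-N\phi}\,dy$ converges as $N\to\infty$ for every $a\in C_c^\infty(O)$. The limit is positive if $a\ge0$ and $a(0)>0$.

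By approximation from above and below, (L) also holds for $a\in C_c(O)$.

### 5.1 The Probability of a Single Escape

Fix an instanton $h$, with the notation of Section 4, and define
$$\mathcal E^\pm=\big\{z:\ \|z-\bar z\|_{[-T,T]}<\delta,\ \ \Gamma^T(z)>\mp\epsilon^3\big\}.$$

**Lemma 5.2.** Let $\delta$ be small enough. Let $\chi:\mathcal X_\kappa\to[0,1]$ be continuous, with $\chi(\bar z)>0$. Suppose that every instanton $h'$ with $\chi(\mathcal Ch')>0$ satisfies $\|\mathcal Ch'-\bar z\|_0\le\delta/2$. Then, for both signs,
$$\mathbb E\big[\chi(\epsilon Z);\ \epsilon Z\in\mathcal E^\pm\big]\sim\frac{(2\pi\epsilon^2)^{(1-d)/2}}{2\pi\|h\|}\int_Ka(y)\,e^{-\mathcal S(y)/\epsilon^2}dy. \tag{5.1}$$
Here $a\ge0$ is continuous and supported in $\{|y|\le C\delta\}$. Where $\mathcal S(y)=S$ it equals $\chi(\mathcal Ch_y)a_0(y)$. The function $a_0$ is continuous, does not depend on $\chi$ or $\delta$, and satisfies $a_0(0)=\det'(1-Q_h)^{-1/2}$.

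*Proof.* Decompose
$$\epsilon Z=(1+\xi)\bar z+\mathcal Cy+\epsilon Z'.$$
The three terms are independent. The scalar $1+\xi$ is centered Gaussian with variance $\epsilon^2/(2S)$, and $y\in K$ is centered Gaussian with covariance $\epsilon^2$ times the identity.

The coordinates $\xi$ and $y$ are bounded linear functions of $\epsilon Z-\bar z\in\mathcal X_\kappa$. Indeed, $q[\cdot,\bar z]=0$ by (4.4), so
$$\xi=\ell(\epsilon Z-\bar z)/(2S),\qquad\langle y,e\rangle=q[\mathcal Ce,\epsilon Z-\bar z]\quad(e\in K).$$

Add the condition $\|\epsilon Z-\bar z\|_\kappa<\delta$ to the event. This only restricts times $|t|\ge T$. By Fernique's theorem in $\mathcal X_{\kappa/2}$, the expectation changes by at most $C\exp(-ce^{\kappa T})$, which is negligible. Now $|\xi|,|y|\le C_1\delta$.

For fixed $y$, make the Cameron–Martin shift $\epsilon Z'\mapsto\mathcal Cg_y+\epsilon Z'$. The expectation becomes
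$$\frac{\sqrt{2S}}{(2\pi\epsilon^2)^{(d+1)/2}}\int dy\ \mathbb E\int d\xi\ \chi(z)\,\mathbf 1\,\exp\Big(-\frac{S(1+\xi)^2+\frac12\|y+g_y\|^2+\epsilon W(g_y)}{\epsilon^2}\Big), \tag{5.2}$$
where $z=(1+\xi)\bar z+\zeta_y+\epsilon Z'$ and $\mathbf 1$ is the indicator that $z$ belongs to the event. On this event,
$$\|\epsilon Z'\|_\kappa+\|\epsilon Z'\|_{[-T,T]}\le C\delta. \tag{5.3}$$

Put $\xi_0=-\Gamma(\bar z+\zeta_y+\epsilon Z'^T)$. By (4.4) and (4.5),
$$\Gamma^T(z)=\xi-\xi_0+O(e^{-\kappa T}).$$
Substitute $\xi=\xi_0+\epsilon^2s$. The constraint on $\Gamma^T$ holds for $s>2\epsilon$ and fails for $s<-2\epsilon$. Also
$$S(1+\xi)^2=\Psi(\zeta_y+\epsilon Z'^T)+2S(1+\xi_0)\epsilon^2s+S\epsilon^4s^2.$$

Since $g_y$ is a critical point, $D\Psi(\zeta_y)Z'+W(g_y)=0$ almost surely. We also have $\|Z'^T\|_\kappa\le\|Z'\|_\kappa$ and $\|Z'-Z'^T\|_{2\kappa}\le2e^{-\kappa T}\|Z'\|_\kappa$. Taylor's theorem and (4.5) therefore show that the exponent in (5.2) is
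$$-\frac{\mathcal S(y)}{\epsilon^2}-2S(1+\xi_0)s-S\epsilon^2s^2-\tfrac12D^2\Psi(\zeta_y)[Z',Z']+O\big(\epsilon+\epsilon\|Z'\|_\kappa^3\big).$$

Because $\ell(Z')=0$, we have $-D^2\Psi(0)[Z',Z']=q[Z',Z']$. After removing the factor $e^{-\mathcal S(y)/\epsilon^2}$, the bound (5.3) shows that the integrand is at most
$$C\,1_{s>-1}\,e^{-Ss}\exp\big(\tfrac12q[Z',Z']+C\delta\|Z'\|^2_\kappa\big).$$
For small $\delta$ this is integrable, by Hölder's inequality, Fernique's theorem and the sentence following (4.7).

Thus (5.2) equals the right side of (5.1) with $a$ replaced by uniformly bounded functions $a_\epsilon^\pm$ on $\{|y|\le C_1\delta\}$. Suppose that $y_\epsilon\to y$ and $\mathcal S(y)=S$. If $\chi(\mathcal Ch_y)>0$, the two norm constraints hold with probability tending to one, since $\|\epsilon Z'\|_{[-T,T]}\to0$ in probability. If $\chi(\mathcal Ch_y)=0$, the integrand tends to zero. Dominated convergence gives
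$$a^\pm_\epsilon(y_\epsilon)\to\chi(\mathcal Ch_y)a_0(y),\qquad a_0(y)=\frac{\mathbb E\exp(-\frac12D^2\Psi(\zeta_y)[Z',Z'])}{1-\Gamma(\bar z+\zeta_y)}.$$

On $\{\mathcal S=S\}$ this limit vanishes for $|y|>C_1\delta/2$. We may therefore multiply it by a cutoff to define $a$. The measure $e^{-\mathcal S/\epsilon^2}dy$ concentrates on $\{\mathcal S=S\}$, so
$$\int(a^\pm_\epsilon-a)\,e^{-\mathcal S/\epsilon^2}dy=o\Big(\int_{|y|\le C_1\delta}e^{-\mathcal S/\epsilon^2}dy\Big).$$
The last integral has the same order as $\int ae^{-\mathcal S/\epsilon^2}dy$. This follows from $\mathcal S\equiv S$ in the nondegenerate case and from (L) in the analytic case. ∎

### 5.2 Counting Escapes

We need a partition of unity that counts each escape once. For each instanton $h$, take $\delta_h\le\rho/2$ small enough for Corollary 4.3 and Lemma 5.2.

If instantons $h_n$ satisfy $\mathcal Ch_n\to\mathcal Ch$ locally uniformly, then $h_n\to h$ in $\mathcal H$. This holds because $\mathcal C$ is injective and the norms are equal. We can therefore choose $R=R_h$ such that every instanton $h'$ with $\|\mathcal Ch'-\mathcal Ch\|_{[-R,R]}\le2/R$ lies in the neighborhood of Lemma 4.4 and satisfies
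$$\|\mathcal Ch'-\mathcal Ch\|_0\le\delta_h/2. \tag{5.4}$$

Put $\tilde\chi_h(z)=(1/R-\|z-\mathcal Ch\|_{[-R,R]})_+$. By compactness there are finitely many instantons $h_j$ and a constant $c_0>0$ such that
$$\sum_j\sum_{n\in\mathbb Z}\tilde\chi_j(\theta_nz)\ge2c_0\qquad\text{for all }z\in\mathcal C\mathcal I.$$
Here and below, the index $j$ refers to the objects attached to $h_j$.

Let $z$ be within a small uniform distance of $\mathcal C\mathcal I$. By (2.2), each $\bar z_j$ has norm greater than $\rho$. Since $\bar z_j$ vanishes at infinity, (5.4) shows that the integers $n$ contributing to the sum lie in an interval of some fixed length $R'$. Define
$$\chi_j(z)=\frac{\tilde\chi_j(z)}{\max\big(c_0,\ \sum_i\sum_{|n|\le R'}\tilde\chi_i(\theta_nz)\big)}.$$
Then
$$\sum_j\sum_{n\in\mathbb Z}\chi_j(\theta_nz)=1\qquad\text{for all $z$ uniformly close to }\mathcal C\mathcal I. \tag{5.5}$$

Lemma 5.2, with (L) in the analytic case, gives
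$$\sum_j\mathbb E\big[\chi_j(\epsilon Z);\ \epsilon Z\in\mathcal E_j^\pm\big]\sim c\,\epsilon^{-\nu}|\log\epsilon|^me^{-S/\epsilon^2}=:k_\epsilon, \tag{5.6}$$
with $c>0$, $\nu$ rational and $m\ge0$ an integer.

Call $t$ a *rest time* if $\|u(t)-\varphi\|\le\epsilon^{1/5}$. Say that $u$ is *settled* at $t$ if it lies in $D$ on $[t-5T,t]$ and every subinterval of length $T$ contains a rest time.

**Lemma 5.3.** Let $a,b$ be integers with $10T\le b-a\le T^2$. Put $J=[a-5T,b+5T]$ and $z=\epsilon Z$. For small $\epsilon$ there are events $E^-\subset E^+$, depending only on $z|_J$, with
$$\mathbb P(E^\pm)=(1+o(1))\big(b-a+O(T)\big)k_\epsilon.$$
Every solution with forcing $z$ on $J$ that is settled at $a$ has the following properties.

(i) Outside $E^+$, it stays in $D$ on $[a,b]$ and is settled at $b$.

(ii) On $E^-$, it leaves $D$ during $[a,b]$.

*Proof.* Let $\mathcal G$ be the event that $z=\mathcal Cg+r$ on $J$, for some $g$ and $r$ with $I(g)\le S+\epsilon$ and $\|r\|_J\le\sqrt\epsilon$. We extend $r$ by constants outside $J$. Since $\mathbb P(\|z\|_J\le\sqrt\epsilon)\to1$, Borell's inequality gives
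$$\mathbb P(\mathcal G^c)\le e^{-1/\epsilon}e^{-S/\epsilon^2}. \tag{5.7}$$
Define
$$\Xi^+=\sum_{n=a-3T}^{b+T}\sum_j\chi_j(\theta_nz)1_{\mathcal E_j^+}(\theta_nz),\qquad\Xi^-=\sum_{n=a+T}^{b-T}\sum_j\chi_j(\theta_nz)1_{\mathcal E_j^-}(\theta_nz),$$
$$E^+=\mathcal G^c\cup\{\Xi^+\ge1\},\qquad E^-=\mathcal G\cap\{\Xi^->0\}.$$

It suffices to prove the pathwise claims along a subsequence of any sequence of paths in $\mathcal G$ with $\epsilon\to0$. We may assume that either $g$ stays a positive distance from $\mathcal I$, or $\theta_sg$ converges to an instanton for some $s=s_\epsilon$.

*Rest times.* Suppose that $u$ is within $o(1)$ of a compact subset of $\mathcal B$ on a subinterval of $J$ of length $T/3$. That interval contains one of length $\sqrt T$ on which the $L^2$ norm of $g$ is $O(\epsilon^{1/4})$. On the second half of the smaller interval, $z=O(\epsilon^{1/4})$. There the solution enters the $\rho$-ball about $\varphi$ in bounded time, and (2.2) then gives a rest time.

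*Proof of (i).* Suppose first that $g$ stays away from $\mathcal I$. Restart the solution at a rest time in $[a-T,a]$ and apply Lemma 2.1. Alternative (b) is impossible: the discarded part of $g$ would have action $o(1)$, so $g$ would approach $\mathcal I$. Alternative (a) gives the claim.

Now suppose that $\theta_sg$ converges to an instanton. If $s<a-2T$ or $s>b+T/2$, then $z=o(1)$ on $[a-T,b]$, and (2.2) gives the claim.

Otherwise, all the nonzero terms of (5.5) have $n=s+O(1)$ and occur in $\Xi^+$. By (5.4), they all satisfy the norm constraint in $\mathcal E_j^+$. Since $\Xi^+<1$, one of them has $\Gamma_j^T(\theta_nz)\le-\epsilon^3$.

Starting from a rest time in $[a-5T,a-4T]$, (2.2) gives $u=\varphi+o(1)$ until time $n-\sqrt T$. By Corollary 4.3 and (2.2), the solution stays in $D$, and $u=\varphi+o(1)$ again after time $n+2\sqrt T$. The observation on rest times shows that $u$ is settled at $b$.

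*Proof of (ii).* On $E^-$, choose a nonzero term $(j,n)$ of $\Xi^-$. By Corollary 4.3, the auxiliary solution started from $\varphi$ at time $n-T$ leaves $D$. Lemma 2.1 then forces $\theta_sg$ to converge to an instanton, and $s=n+O(1)$.

Hence $z=o(1)$ on $[a-5T,n-T]$. Every solution settled at $a$ therefore has $u(n-T)=\varphi+o(1)$, and leaves $D$ during $[n,n+T]\subset[a,b]$. Such a solution exists, since we may start from $\varphi$ at time $a-5T$. By (i), this shows that $E^-\subset E^+$.

*Probabilities.* The preceding argument and (5.5) show that $\Xi^-\le1$ on $\mathcal G$. Therefore
$$\mathbb E[\Xi^-]-CT^2\,\mathbb P(\mathcal G^c)\le\mathbb P(E^-)\le\mathbb P(E^+)\le\mathbb E[\Xi^+]+\mathbb P(\mathcal G^c).$$
Stationarity, (5.6) and (5.7) complete the proof. ∎

### 5.3 Proof of Theorem 5.1

*The exponential law.* Put $a_0=5T$, $b_i=a_i+T^2$ and $a_{i+1}=b_i+10T$. By (2.2), $u$ is settled at $a_0$ with probability tending to one, uniformly in the initial condition.

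The intervals $J_i=[a_i-5T,b_i+5T]$ have disjoint interiors. Let $Z^{(i)}$ be a copy of $Z$ driven by $W$ on $J_i$, and by a fresh independent noise before $J_i$. The paths $Z^{(i)}|_{J_i}$ are independent. By (2.1), $u$ has forcing $\epsilon Z^{(i)}$ on $J_i$.

Apply Lemma 5.3 on $[a_i,b_i]$ with this forcing, obtaining independent pairs of events $E_i^\pm$. Apply it also on each gap $[b_i,a_{i+1}]$ with forcing $\epsilon Z$.

Let $N=\lfloor t/(k_\epsilon T^2)\rfloor$. The probability that the event $E^+$ of one of the first $N$ gaps occurs is $O(NTk_\epsilon)=o(1)$. Likewise $\sum_{i<N}\mathbb P(E_i^+\setminus E_i^-)=o(1)$. Off these exceptional events, induction shows that $\tau>a_N$ exactly when no $E_i^+$ with $i<N$ occurs. Hence
$$\mathbb P(\tau>a_N)=\big(1-(1+o(1))k_\epsilon T^2\big)^N+o(1)\to e^{-t}.$$
Since $k_\epsilon a_N\to t$, the limit law follows. It also shows that the asymptotic form of $k_\epsilon$ does not depend on the partition of unity.

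*Part (i).* Lemma 4.4 and compactness show that $\mathcal I$ is a finite union of shift orbits. In (5.1) we have $d=1$ and $\mathcal S\equiv S$, so $\nu=m=0$. Change variables by $h_y=\theta_sh_j$, noting that $|y'(0)|=\|\dot h_j\|$. Given $\eta>0$, choose the neighborhoods so small that the $j$th term of (5.6) is, up to a factor in $[1-\eta,1+\eta]$,
$$c(h_j)\,e^{-S/\epsilon^2}\int_{\mathbb R}\chi_j(\theta_s\bar z_j)\,ds.$$
The constant $c(h)$ is invariant under shifts, and $\chi_j$ vanishes on the orbits not containing $h_j$. By (5.5), the integrals belonging to one orbit sum to one. Letting $\eta\to0$ proves (i).

*Part (ii).* Let $d\ge2$ at $h$, and include $h$ among the $h_j$. The number $d$ is the nullity of the Hessian of $I$ on the hypersurface $\{\Gamma\circ\mathcal C=0\}$. This nullity is unchanged by time shifts and by the reduction to $\mathcal S$. Hence $D^2\mathcal S$ vanishes along the curve $y(s)$ of Lemma 4.4.

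It follows that $\mathcal S-S$ is at most a constant times the cube of the distance to that curve. The integral in (5.1) is then at least a constant times $\epsilon^{2(d-1)/3}e^{-S/\epsilon^2}$. Thus $\nu\ge(d-1)/3>0$.

*Part (iii).* The unforced time-one map takes $\overline D$ into a compact set. Cover this set by finitely many neighborhoods, using Assumption 5, and apply the Cameron–Martin formula to the corresponding controls. This gives $S'<S$ and $t_1<\infty$ with the following property. From every point of $D$, with probability at least $e^{-S'/\epsilon^2}$, the solution leaves $D$ or enters the $\rho$-ball about $\varphi$ by time $t_1$.

Since $1/k_\epsilon\gg e^{S'/\epsilon^2}$, one of these occurs by time $1/k_\epsilon$ with probability tending to one. The strong Markov property and the uniform limit law give
$$\sup_{u_0\in D}\mathbb P(k_\epsilon\tau>2)\le\tfrac12$$
for small $\epsilon$. So $k_\epsilon\tau$ has uniformly exponential tails, and its moments converge. ∎

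## 6 The Lifetime of Waves and Oscillations

A wave is stable only modulo its phase, so Assumption 3 fails for it. We remove the neutral direction by observing the solution in a frame that follows the wave. The position of the frame is differentiable in time, so the noise remains additive.

Let $\mathcal T_\alpha$, $\alpha\in\mathbb R/2\pi\mathbb Z$, be a strongly continuous group of isometries on $X$, $Y$ and $H$. Suppose that it commutes with $P_t$, $F$ and $B$, that it preserves $D$, and that its generator $\Lambda$ is bounded from $X$ to $Y$. Translations of the circle and rotations of the components are examples.

A *wave* is an unforced solution $\mathcal T_{\omega t}\phi$ with $0\ne\Lambda\phi\in X$. We require that $0$ be an algebraically simple eigenvalue of $A-\omega\Lambda+DF(\phi)$; its eigenvector is $\Lambda\phi$. The wave is *stable* if the remaining spectrum is strictly stable, as in [22]. It is a *saddle wave* if the remaining spectrum satisfies the conditions for a saddle.

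Let $\varphi$ be a stable wave and $\mathcal M=\{\mathcal T_\alpha\varphi\}$. Consider controlled solutions whose distance from $\mathcal M$ tends to zero as $t\to-\infty$. Call such a solution returning if the same holds as $t\to+\infty$. Define $\mathcal B$, $S$, $\mathcal W$ and instantons accordingly.

**Assumption 6.**

(i) $S<\infty$ and $\mathcal W\subset D$. Every instanton path approaches the group orbit of a saddle wave. Modulo the group, one branch of its unstable manifold tends to $\mathcal M$, and the other leaves $\overline D$.

(ii) For some integer $n\ge1$ we have $\mathcal T_{2\pi/n}\varphi=\varphi$, and there is $\Theta:X\to\mathbb C$ with $\Theta(\mathcal T_\alpha u)=e^{in\alpha}\Theta(u)$. The function $\Theta$ is a polynomial in finitely many functionals from the domain of $A^*$ in $Y^*$. It is bounded away from zero on $\mathcal W$ and on the branches tending to $\mathcal M$.

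Part (ii) says that the wave has a definite position until it is destroyed. A Fourier coefficient is a typical choice of $\Theta$.

For $\beta>0$, define the frozen nonlinearity
$$\hat F(u)=F(u)-\beta\,\big(\operatorname{Im}\Theta(u)\big)\Lambda u.$$
Here and below, the factor $\operatorname{Im}\Theta$ is cut off outside a ball containing $\overline D$ and those branches.

**Theorem 6.1.** Suppose that Assumptions 1, 2 and 6 hold, together with the conditions on $F$ in Assumption 3. For large $\beta$, the equation with nonlinearity $\hat F$ satisfies Assumptions 1–4 at a point $\hat\varphi\in\mathcal M$, with the same barrier $S$. Its exit time from $D$ has the same law as the lifetime of the wave started on $\mathcal M$.

Consequently, the conclusions of Theorem 5.1 hold for the wave if $F$ is analytic on $D$, or if the instantons of the frozen equation are nondegenerate. In the latter case the prefactor is given by (4.8), computed with $\hat F$.

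*Proof.* Define $\hat u_t=\mathcal T_{-\alpha_t}u_t$, where $\dot\alpha_t=\beta\operatorname{Im}\Theta(\hat u_t)$. By Lévy's characterization, $\hat W=\int\mathcal T_{-\alpha}\,dW$ is a cylindrical Wiener process. Test against eigenvectors of the group in the domain of $A^*$, and use the product rule. This gives
$$d\hat u=[A\hat u+\hat F(\hat u)]\,dt+\epsilon B\,d\hat W.$$
Since $D$ is invariant, $u$ and $\hat u$ leave it at the same time. The same transformation takes controlled solutions to controlled solutions with equal action. It is inverted by integrating $\dot\alpha$.

Along a controlled solution, the angle $\vartheta=\arg\Theta(\hat u)$ satisfies
$$\dot\vartheta=\frac d{dt}\arg\Theta(u)-n\beta|\Theta(u)|\sin\vartheta. \tag{6.1}$$
On the sets in Assumption 6(ii), the first term is at most $C(1+\|g(t)\|)$ in modulus, where $g$ is the control. Take $\beta$ large and suppose that $I(g)\le S+1$. By Gronwall's inequality and Cauchy–Schwarz, a solution of (6.1) that starts in $[-\frac12,\frac12]$ stays in $[-1,1]$. Such solutions attract one another exponentially.

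For each of the waves $\phi$ under consideration, (6.1) has a stable rest point $\vartheta_\phi=O(1/\beta)$. The finitely many points $\hat\phi$ of its group orbit with this angle are equilibria of the frozen equation. For $\varphi$ there is only one such point, $\hat\varphi$.

The frozen linearization at $\hat\phi$ differs from $A-\omega\Lambda+DF(\hat\phi)$ by an operator with range $\mathbb R\Lambda\hat\phi$. This moves the zero eigenvalue to
$$-n\beta|\Theta(\hat\phi)|\cos\vartheta_\phi<0.$$
It changes neither the rest of the spectrum nor the unstable left eigenvector. Hence $\hat\varphi$ is linearly stable, and saddle waves become saddles.

A frozen path from $\hat\varphi$ with action at most $S$ corresponds to a path in $\mathcal W$, so $|\vartheta|\le1$ along it. If the original path approaches the orbit of a wave $\phi$, then (6.1) gives $\vartheta\to\vartheta_\phi$. The frozen path then converges to one of the equilibria $\hat\phi$. In particular, the frozen barrier is at least $S$.

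Conversely, take a controlled path from $\mathcal M$ with action at most $S+1$. Equation (6.1) has a solution in $[-1,1]$ on a negative half-line. This yields a frozen path from $\hat\varphi$ with the same action, which cannot return unless the original path does. So the two barriers are equal.

Frozen instantons thus correspond to instantons, and converge to saddles. The same argument, applied to the unstable branches, verifies the rest of Assumption 4. Theorem 5.1 now gives the limit law.

Finally, suppose that Assumption 5 holds for the original equation. The proof of Theorem 5.1(iii) then applies with a small neighborhood of $\mathcal M$ in place of the $\rho$-ball, because $\alpha_0$ can be chosen freely. ∎

## 7 The Bouchet–Reygner Formula

Let $X=Y=H=\mathbb R^N$, with $B$ invertible. Write $b=A+F$ for the drift and $\mathsf a=BB^{\mathsf T}$. Bouchet and Reygner [9] derived a formula for the prefactor, by formal asymptotics, under the hypothesis that the quasipotential is smooth near the instanton. Together with Theorem 5.1, the next result proves it for constant diffusion matrix.

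**Theorem 7.1.** Suppose that Assumptions 1–4 hold, and let $h$ be an instanton with path $\bar u$. Let $V$ be a $C^3$ function near the closure of $\bar u(\mathbb R)$ such that
$$b\cdot\nabla V+\tfrac12\nabla V\cdot\mathsf a\nabla V=0,\qquad h=B^{\mathsf T}\nabla V(\bar u).$$
Suppose that $R_0=D^2V(\varphi)$ and $R_*=D^2V(\varphi_*)$ are invertible. Then $h$ is nondegenerate, and
$$c(h)=\frac\lambda{2\pi}\sqrt{\frac{\det R_0}{|\det R_*|}}\ \exp\Big(-\int_{\mathbb R}\mathfrak f(t)\,dt\Big),\qquad\mathfrak f=\big(\operatorname{div}b+\tfrac12\operatorname{tr}(\mathsf aD^2V)\big)(\bar u).$$

*Proof.* Along $\bar u$, put $p=\nabla V$, $R=D^2V$, $\mathsf J=Db$ and $\mathsf N=\sum_ip_iD^2b_i$. The equation for $V$ and its first two derivatives give
$$p\cdot\dot{\bar u}=\tfrac12|h|^2,\qquad\dot p=R\dot{\bar u}=-\mathsf J^{\mathsf T}p,\qquad\dot R+R\mathsf J+\mathsf J^{\mathsf T}R+R\mathsf aR+\mathsf N=0. \tag{7.1}$$
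Since $p\in L^2$, it decays exponentially at both ends, and $\bar u$ converges exponentially.

At both equilibria, $\mathsf J+\mathsf aR=-R^{-1}\mathsf J^{\mathsf T}R$. Taking traces shows that $\mathfrak f$ vanishes there, so $\mathfrak f$ is integrable. The same identity shows that $R_0^{-1}$ is the stationary covariance of the linearization at $\varphi$. It also shows that $x\cdot R_*x$ decreases strictly along the linearized flow at $\varphi_*$, so $R_*$ is positive definite on $\ker\psi$.

*Nondegeneracy.* For $g\perp h$, let $v=\mathcal L^{-1}\mathcal Cg$. Then $\dot v=\mathsf Jv+Bg$ and $v(\pm\infty)=0$. Use (4.6), and integrate the derivative of $v\cdot Rv$, to obtain
$$\langle(1-Q_h)g,g\rangle=\int\big(|g|^2-v\cdot\mathsf Nv\big)\,dt=\int|g-B^{\mathsf T}Rv|^2\,dt.$$
Thus $g\in K$ implies that $\dot v=(\mathsf J+\mathsf aR)v$. At the saddle this matrix is hyperbolic with exactly one stable eigenvalue. The solutions decaying at $+\infty$ form a line, so $d=1$.

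*The determinant.* Let $v$ be the causal solution of $dv=\mathsf Jv\,dt+B\,dW$. By (7.1), $p(t)\cdot v(t)=\int_{-\infty}^th\cdot dW$. Let $\mathfrak m$ be the law of the noise conditioned on $W(h)=0$, weighted by $\exp(\frac12\int v\cdot\mathsf Nv\,dt)$. We compute the density of $p(t)\cdot v(t)$ under $\mathfrak m$ in two ways.

First, under the conditioning, $Z=Z'+\eta\,\mathcal C\dot h/\|\dot h\|$ with $\eta$ standard normal. Then
$$q[Z,Z]=q[Z',Z']+\eta^2,\qquad v=\mathcal L^{-1}Z'+\eta\,\dot{\bar u}/\|\dot h\|.$$
The weight cancels the Gaussian factor in the law of $\eta$. By (4.7), the density is the constant
$$\frac{\|\dot h\|\det{}'(1-Q_h)^{-1/2}}{\sqrt{2\pi}\ p(t)\cdot\dot{\bar u}(t)}. \tag{7.2}$$

Second, we use the Markov property at time $t$. Let $\varrho_t$ be the unconditioned density of $v(t)$, weighted by $\exp(\frac12\int_{-\infty}^tv\cdot\mathsf Nv)$. We claim that
$$\varrho_t(x)=(2\pi)^{-N/2}\sqrt{\det R_0}\ \exp\Big(-\int_{-\infty}^t\mathfrak f-\tfrac12x\cdot R(t)x\Big). \tag{7.3}$$
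Indeed, $\varrho_t$ is a multiple of a centered Gaussian density for very negative $t$, and it tends to the stationary density as $t\to-\infty$. The forward Feynman–Kac equation propagates its quadratic form by the Riccati equation in (7.1), and its amplitude at the rate $-\mathfrak f$. The Riccati solution with limit $R_0$ is unique, because $\mathsf J+\mathsf aR$ has only unstable eigenvalues at $\varphi$. This proves (7.3).

Put $\sigma_t^2=\int_t^\infty|h|^2$ and
$$\Phi_t(x)=\mathbb E\Big[\exp\Big(\tfrac12\int_t^\infty v\cdot\mathsf Nv\Big)\,\Big|\,v(t)=x,\ W(h)=0\Big].$$
By Bayes' formula, the density of $v(t)$ under $\mathfrak m$ is
$$\|h\|\,\sigma_t^{-1}e^{-(p(t)\cdot x)^2/(2\sigma_t^2)}\varrho_t(x)\Phi_t(x).$$
Comparing with (7.2) at $p(t)\cdot x=0$ gives, for all large $t$,
$$c(h)=\frac{p(t)\cdot\dot{\bar u}(t)}{\sqrt{2\pi}\,\sigma_t\,|p(t)|}\int_{p(t)^\perp}\varrho_t(x)\Phi_t(x)\,dx. \tag{7.4}$$

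Now let $t\to\infty$. The conditioning in $\Phi_t$ removes the growing mode. The conditioned process is Gaussian, with mean $O(|x|)$ and bounded variance, uniformly in $t$. Since $\mathsf N$ decays exponentially, $\Phi_t(x)=\exp\big(o(1)(1+|x|^2)\big)$.

The decaying adjoint solution $p$ aligns with $\psi$, and $\dot p=-\lambda p+o(|p|)$. By (7.1),
$$p\cdot\dot{\bar u}\sim\lambda\sigma_t^2,\qquad p\cdot R^{-1}p\sim-\sigma_t^2.$$
Finally,
$$\frac1{|p|}\int_{p^\perp}e^{-x\cdot Rx/2}\,dx=(2\pi)^{(N-1)/2}\big(\det R\ \,p\cdot R^{-1}p\big)^{-1/2}.$$
Substituting these relations and (7.3) into (7.4) proves the formula. ∎

**Remark.** If $b=-\nabla U$ and $B=1$, then $V=2U$ and $\mathfrak f=0$, and we recover the classical Eyring–Kramers law. When no smooth $V$ exists, Theorem 7.1 does not apply, but Theorem 5.1 still does.

## References

1. V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, *Singularities of Differentiable Maps*, Vol. II, Birkhäuser, 1988.
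2. R. Azencott, Petites perturbations aléatoires des systèmes dynamiques: développements asymptotiques, *Bull. Sci. Math.* 109 (1985).
3. F. Barret, Sharp asymptotics of metastable transition times for one dimensional SPDEs, *Ann. Inst. H. Poincaré Probab. Statist.* 51 (2015).
4. G. Ben Arous, Méthodes de Laplace et de la phase stationnaire sur l'espace de Wiener, *Stochastics* 25 (1988).
5. N. Berglund and B. Gentz, Sharp estimates for metastable lifetimes in parabolic SPDEs: Kramers' law and beyond, *Electron. J. Probab.* 18 (2013).
6. W.-J. Beyn and V. Thümmler, Freezing solutions of equivariant evolution equations, *SIAM J. Appl. Dyn. Syst.* 3 (2004).
7. V. I. Bogachev, *Gaussian Measures*, AMS, 1998.
8. M. van den Bosch and H. J. Hupkes, Multidimensional stability of planar travelling waves for stochastically perturbed reaction-diffusion systems, arXiv:2406.04232.
9. F. Bouchet and J. Reygner, Generalisation of the Eyring–Kramers transition rate formula to irreversible diffusion processes, *Ann. Henri Poincaré* 17 (2016).
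10. A. Bovier, M. Eckhoff, V. Gayrard and M. Klein, Metastability in reversible diffusion processes I, *J. Eur. Math. Soc.* 6 (2004).
11. K. Breitung, Asymptotic approximations for multinormal integrals, *J. Eng. Mech.* 110 (1984).
12. M. V. Day, On the exponential exit law in the small parameter exit problem, *Stochastics* 8 (1983).
13. R. S. Ellis and J. S. Rosen, Asymptotic analysis of Gaussian integrals. I, *Trans. Amer. Math. Soc.* 273 (1982); II, *Comm. Math. Phys.* 82 (1981).
14. A. Etheridge, R. Forien, T. Hughes and S. Penington, Fluctuations for fully pushed stochastic fronts, arXiv:2604.00128.
15. M. I. Freidlin and A. D. Wentzell, *Random Perturbations of Dynamical Systems*, 3rd ed., Springer, 2012.
16. T. Grafke, T. Schäfer and E. Vanden-Eijnden, Sharp asymptotic estimates for expectations, probabilities, and mean first passage times in stochastic systems with small noise, *Comm. Pure Appl. Math.* 77 (2024).
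17. J. Krüger and W. Stannat, Front propagation in stochastic neural fields: a rigorous mathematical framework, *SIAM J. Appl. Dyn. Syst.* 13 (2014).
18. C. Landim, M. Mariani and I. Seo, Dirichlet's and Thomson's principles for non-selfadjoint elliptic operators with application to non-reversible metastable diffusion processes, *Arch. Ration. Mech. Anal.* 231 (2019).
19. J. Lee and I. Seo, Non-reversible metastable diffusions with Gibbs invariant measure I: Eyring–Kramers formula, *Probab. Theory Related Fields* 182 (2022).
20. D. Le Peutrec and L. Michel, Sharp spectral asymptotics for nonreversible metastable diffusion processes, *Probab. Math. Phys.* 1 (2020).
21. D. Le Peutrec, L. Michel and B. Nectoux, Eyring–Kramers formula for the mean exit time of non-Gibbsian elliptic processes: the non characteristic boundary case, preprint, 2025.
22. J. MacLaurin, Metastability of waves, patterns and oscillations subject to spatially-extended noise, arXiv preprint, 2020.
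23. R. S. Maier and D. L. Stein, Limiting exit location distributions in the stochastic exit problem, *SIAM J. Appl. Math.* 57 (1997).
24. K. Mischaikow, H. Smith and H. R. Thieme, Asymptotically autonomous semiflows: chain recurrence and Lyapunov functions, *Trans. Amer. Math. Soc.* 347 (1995).
25. K. J. Palmer, Exponential dichotomies and transversal homoclinic points, *J. Differential Equations* 55 (1984).
26. M. Salins and K. Spiliopoulos, Metastability and exit problems for systems of stochastic reaction-diffusion equations, *Ann. Probab.* 49 (2021).
27. T. Schorlepp, S. Tong, T. Grafke and G. Stadler, Scalable methods for computing sharp extreme event probabilities in infinite-dimensional stochastic systems, *Stat. Comput.* 33 (2023).
28. S. Watanabe, *Algebraic Geometry and Statistical Learning Theory*, Cambridge University Press, 2009.
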